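\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\large\bf Vanishing viscosity and renormalization for planar flows with point vortices}\\[2em]
{\bf Abstract:} We consider the vanishing viscosity limit in the plane when the initial vorticity is the sum of an arbitrary nonnegative finite measure and an integrable function. We prove that every limit is a weak solution of the Euler equations, so that Poupaud's diagonal defect vanishes and Delort's theorem holds without any assumption on the energy. If the measure is a single point vortex, we show that the vortex persists for all times and that the $L^1$ background is a renormalized solution of the vortex-wave system. The same holds for several vortices of equal sign if the background is in $L^p$ with $p>2$. For one vortex in an $L^2$ background, the viscous core approaches the Lamb--Oseen vortex and, under a logarithmic moment condition, the energy is conserved.
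\end{flushleft}

\tableofcontents

\section{Introduction}

Many planar incompressible flows are modelled by vorticities that are measures. Vortex sheets live on curves, point vortices are atoms, and an integrable background accounts for the rest. For the Navier--Stokes equations, every finite measure is an admissible initial vorticity \cite{GMO,GG}. The inviscid limit of these solutions is poorly understood once the kinetic energy is locally infinite, as it always is in the presence of a point vortex.

This paper addresses two questions about this limit. The first is whether it solves the Euler equations. The second is whether point vortices survive in a rough background, and whether the background is then transported by the flow, that is, renormalized in the sense of DiPerna and Lions \cite{DL}.

For integrable vorticities, renormalization of vanishing viscosity solutions was proved in \cite{CS,CNSS} and strong convergence in \cite{CCS}. Energy conservation for $L^p$ vorticities is due to \cite{CLLS}. Nobili and Seis \cite{NS} obtained renormalization and energy conservation for axisymmetric flows, and we start from their approach. They freeze the viscous velocity and treat the vorticity equation as a linear one. Its adjoint identifies the inviscid limit even if the transport term is not integrable, and its smoothing properties show that the viscous dissipation is negligible. A point vortex dissipates an infinite amount of energy, so the second conclusion fails in our setting. Used with its optimal constant, however, the smoothing estimate says that a vortex never dissipates more than the Lamb--Oseen vortex does. This leaves it with too much energy to break up.

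We now describe the model. The Navier--Stokes equations in vorticity form are
\begin{equation}\label{NS}
\partial_t\omega_\nu+u_\nu\cdot\grad\omega_\nu=\nu\Delta\omega_\nu,\qquad u_\nu=K*\omega_\nu,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
We fix an arbitrary $T>0$ and consider initial data
\begin{equation}\label{data}
\omega_0=\sigma_0+\xi_0,\qquad \sigma_0\ge0\mbox{ a finite measure},\qquad \xi_0\in L^1(\R^2).
\end{equation}
Accordingly, $\omega_\nu=\sigma_\nu+\xi_\nu$, where $\sigma_\nu$ and $\xi_\nu$ solve the linear equation
\begin{equation}\label{lin}
\partial_t\theta+u_\nu\cdot\grad\theta=\nu\Delta\theta
\end{equation}
with initial data $\sigma_0$ and $\xi_0$. Nonpositive measures $\sigma_0$ reduce to \eqref{data} by a reflection.

The Euler equations are understood in the symmetrized form of Delort \cite{De} and Schochet \cite{Sch}. We put $K(0)=0$ and define, for a Lipschitz vector field $F$ and a finite measure $\omega$,
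\[
Q(F,\omega)=\frac12\iint K(x-y)\cdot\big(F(x)-F(y)\big)\,d\omega(x)d\omega(y).
\]
The integrand is bounded by $\|\grad F\|_{L^\infty}$. If $F$ is bounded and $\omega\in L^1\cap L^\infty$, then $Q(F,\omega)=\int F\cdot(K*\omega)\,\omega\,dx$.

\begin{definition}
A bounded, narrowly continuous family of finite measures $\omega(t)$, $t\in[0,T]$, is a \emph{weak solution} of the Euler equations with initial datum $\omega_0$ if
\begin{equation}\label{weak}
\int\varphi\,d\omega(t)=\int\varphi\,d\omega_0+\int_0^tQ(\grad\varphi,\omega(s))\,ds
\end{equation}
for all $t\in[0,T]$ and $\varphi\in C_c^\infty(\R^2)$.
\end{definition}

The convention $K(0)=0$ expresses that a point vortex does not move itself. With it, solutions of the point vortex system are weak solutions. It also makes the integrand of $Q$ discontinuous on the diagonal, which is the obstacle in our first result.

\begin{theorem}[Convergence to Euler]\label{T1}
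Assume \eqref{data}. Every sequence of viscosities tending to zero has a subsequence along which, for all $t\in[0,T]$,
\[
\sigma_\nu(t)\to\sigma(t)\ \mbox{narrowly},\qquad \xi_\nu(t)\to\xi(t)\ \mbox{weakly in }L^1(\R^2).
\]
For every such limit, $\omega=\sigma+\xi$ is a weak solution of the Euler equations with initial datum $\omega_0$.
\end{theorem}

For data of locally finite energy, this is the theorem of Delort \cite{De}, see \cite{Maj,Sch} for the viscous approximation. There the energy keeps the vorticity from forming atoms, and the diagonal plays no role. Recent results on the dissipation in that class are in \cite{DP,ELL}. The existence result for vorticities of arbitrary sign in \cite{Li} makes no claim on viscous limits. For general nonnegative measures, Poupaud \cite{Po} obtained \eqref{weak} only up to a \emph{diagonal defect measure} carried by the atoms of the solution. As far as we know, it has been open since then whether this term can be removed, and even whether weak solutions exist for all such data. Theorem \ref{T1} answers both questions.

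Suppose next that
\begin{equation}\label{points}
\sigma_0=\sum_{i=1}^N\gamma_i\delta_{z_i^0},\qquad\gamma_i>0,\qquad z_i^0\ne z_j^0\mbox{ for }i\ne j.
\end{equation}
The expected limit is the \emph{vortex-wave system} of Marchioro and Pulvirenti \cite{MP},
\begin{align}
&\partial_t\xi+u\cdot\grad\xi=0,\qquad u=v+\sum_i\gamma_iK(\cdot-z_i),\qquad v=K*\xi,\label{VW1}\\
&\dot z_i=v(t,z_i)+\sum_{j\ne i}\gamma_jK(z_i-z_j).\label{VW2}
\end{align}
Unless $\xi\in L^p$ with $p>2$, the product $u\xi$ need not be integrable and $v$ need not have a value at $z_i$. In that case we read \eqref{VW1} in the following sense, and \eqref{weak} takes the place of \eqref{VW2}.

\begin{definition}
A function $\xi$ is a \emph{renormalized solution} of the transport equation in \eqref{VW1} with initial datum $\xi_0$ if $\beta(\xi)$ is a distributional solution with initial datum $\beta(\xi_0)$ for every bounded $\beta\in C^1(\R)$. A \emph{regular Lagrangian flow} of $u$ is a measurable map $X$ such that $t\mapsto X_t(x)$ is an integral curve of $u$ starting at $x$ for a.e.\ $x$, and $(X_t)_\#dx\le C\,dx$ for all $t$.
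\end{definition}

\begin{theorem}[Renormalization]\label{T2}
Assume \eqref{data} and \eqref{points}. If $N\ge2$, assume in addition that $\xi_0\in L^p(\R^2)$ for some $p>2$. Let $\sigma$ and $\xi$ be as in Theorem \ref{T1}.

\noindent(i) It holds that $\sigma(t)=\sum_i\gamma_i\delta_{z_i(t)}$ on $[0,T]$. The vortices never meet, and
\begin{equation}\label{half}
|z_i(t)-z_i(s)|=o\big(|t-s|^{1/2}\big)\quad\mbox{uniformly as }|t-s|\to0.
\end{equation}
If $\xi_0\in L^p$ for some $p>2$, the curves $z_i$ are $C^1$ and solve \eqref{VW2}.

\noindent(ii) The field $u$ has a unique regular Lagrangian flow $X$. This flow preserves the Lebesgue measure, and $\xi(t,X_t(x))=\xi_0(x)$. In particular, $\xi$ is a renormalized solution. Moreover, $\xi_\nu\to\xi$ strongly in $C([0,T];L^q(\R^2))$ for every $q\in[1,\infty)$ such that $\xi_0\in L^q$.
\end{theorem}

For $N=1$, the law of motion contained in \eqref{weak} is explicit. With a cut-off function $\chi$, the test function $x\chi(x/R)$ gives the balance of momentum
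\[
\gamma_1\big(z_1(t)-z_1^0\big)=-\lim_{R\to\infty}\int x\chi(x/R)\big(\xi(t)-\xi_0\big)\,dx.
\]

Solutions of the vortex-wave system were constructed for bounded backgrounds in \cite{MP} and for $p>2$ in \cite{LMN}. Their Lagrangian structure is studied in \cite{LM,CLMN}, and a derivation from the Euler equations is given in \cite{Bj}. We know of no earlier existence result for general backgrounds in $L^p$ with $p\le2$. The inviscid limit without background was established by Marchioro \cite{Mar} and Gallay \cite{Ga}, see \cite{WYZ} for the half-plane. The closest work is that of Nguyen and Nguyen \cite{NN}. They justify the vortex-wave system locally in time, with rates, for smooth backgrounds that vanish near the vortex. Theorem \ref{T2} is global in time and requires neither smoothness nor separation.

Our last result describes the energy and the vortex core. We write $h_\tau(x)=(4\pi\tau)^{-1}e^{-|x|^2/4\tau}$ and $G(x)=-\frac1{2\pi}\log|x|$.

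\begin{theorem}[Energy conservation]\label{T3}
In the setting of Theorem \ref{T2}, let $N=1$ and $\xi_0\in L^1\cap L^2(\R^2)$. There are points $z_\nu(t)$, converging to $z_1(t)$ uniformly, such that
\[
\sup_{0<t\le T}\big\|\omega_\nu(t)-\xi(t)-\gamma_1h_{\nu t}(\cdot-z_\nu(t))\big\|_{L^1}\to0.
\]
If also $\int\log(2+|x|)|\xi_0|\,dx<\infty$, then the energy
\[
H=\frac12\int\xi\,G*\xi\,dx+\gamma_1\,G*\xi(z_1)
\]
is constant in time.
\end{theorem}

We do not prove uniqueness of the limit or rates of convergence, and we do not treat point vortices of different signs. The use of the energy to keep an inviscid vortex concentrated goes back to Turkington \cite{Tu}.

Throughout, $\nu$ is small and $L=\log\frac1\nu$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $T$ and the data, but not on $\nu$. The function $\chi$ is smooth, radial and nonincreasing, equal to $1$ on $B_1(0)$ and to $0$ outside $B_2(0)$.

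Section \ref{S2} develops the linear transport theory for velocities with moving singularities. Section \ref{S3} collects estimates for the viscous problem. Theorem \ref{T1} is proved in Section \ref{S4}, the two parts of Theorem \ref{T2} in Sections \ref{S5} and \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}. An estimate on the energy flux is deferred to the appendix.

\section{Linear transport with moving point singularities}\label{S2}

In this section, $u$ is a given field of the form \eqref{VW1}. We assume that $\{\xi(t)\}_{t\le T}$ is bounded and equi-integrable in $L^1$, and that the curves $z_i$ never meet and satisfy \eqref{half}. Then $u$ is bounded in $L^1+L^\infty$, uniformly in time, and
\begin{equation}\label{m}
m(r):=\sup_{t,y}\int\frac{r\,|\xi(t,x)|}{r+|x-y|}\,dx\to0\quad\mbox{as }r\to0,
\end{equation}
as is seen by splitting the integral at $|x-y|=\sqrt r$. We shall repeatedly use the identity
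\begin{equation}\label{Kid}
|K(x)-K(y)|=\frac{|x-y|}{2\pi|x||y|}.
\end{equation}

We call a finite nonnegative measure $\eta$ on $C([0,t];\R^2)$ \emph{admissible} if it is concentrated on integral curves of $u$ and its time marginals have uniformly bounded densities. Ambrosio's superposition principle, see \cite{AC}, takes the following form here.

\begin{theorem}[\cite{AC}]\label{super}
Let $\theta\ge0$ be a weakly continuous distributional solution of $\partial_s\theta+\grad\cdot(u\theta)=0$ on $[0,t]$ that is bounded in $L^1\cap L^\infty$. Then there is an admissible measure with marginals $\theta(s)\,dx$.
\end{theorem}

For Lipschitz curves $z_i$, it is known that almost no trajectory meets a vortex \cite{CLMN}. We show that \eqref{half} suffices.

\begin{lemma}\label{avoid}
If $\eta$ is admissible, then $\eta$-a.e.\ curve stays at positive distance from the vortices.
\end{lemma}

\begin{proof}
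Let $z^r$ be the piecewise linear interpolation of $z_i$ on a grid of mesh comparable to $r^2$. By \eqref{half}, $|z^r-z_i|=o(r)$ and $|\dot z^r|=o(1/r)$. Set $\zeta(s,x)=\chi((x-z^r(s))/r)$. Since $\chi$ is radial, $K(x-z^r)\cdot\grad\zeta=0$. On the support of $\grad\zeta$, we have $|K(x-z_i)-K(x-z^r)|=o(1/r)$ by \eqref{Kid}, and the velocity of the other vortices is bounded. Moreover, $\int_{B_{2r}(y)}|v|\,dx\lesssim rm(r)$ for all $y$. Hence
\[
\int|\partial_s\zeta+u\cdot\grad\zeta|\,dx\to0\quad\mbox{as }r\to0,
\]
uniformly in $s$. A curve $X$ that meets $z_i$ satisfies
\[
1\le\zeta(0,X(0))+\int_0^t|\partial_s\zeta+u\cdot\grad\zeta|(s,X(s))\,ds.
\]
The $\eta$-integral of the right-hand side tends to zero because the marginals are bounded.
\end{proof}

Away from the vortices, we can use the logarithmic estimate of Crippa and De Lellis \cite{CDL} with the splitting of Bouchut and Crippa \cite{BC}.

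\begin{lemma}\label{det}
Let $\eta$ be admissible and $s\in[0,t]$. Then the disintegration of $\eta$ with respect to the position at time $s$ consists of Dirac masses.
\end{lemma}

\begin{proof}
Let $\eta_x$ be the disintegration, and let $\pi$ be the integral of $\eta_x\otimes\eta_x$ against the marginal at time $s$. We have to show that $X=Y$ for $\pi$-a.e.\ pair $(X,Y)$. Let $E_r$ be the set of pairs in which both curves keep a distance $r$ from the vortices.

Given $\eps>0$, write $\xi=\xi'+\xi''$, with $\xi'$ bounded in $L^1\cap L^\infty$ and $\|\xi''\|_{L^1}\le\eps$ at all times. With $k_\delta(x)=|x|^{-1}(\delta+|x|)^{-1}$, identity \eqref{Kid} implies
\[
\frac{|K(x)-K(y)|}{\delta+|x-y|}\lesssim k_\delta(x)+k_\delta(y).
\]
We use this for $\xi''$. For $K*\xi'$ we use the usual bound of difference quotients by the maximal function $\mathcal M$ of the gradient. For a.e.\ $x,y$ at distance at least $r$ from the vortices, this gives
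\[
\frac{|u(x)-u(y)|}{\delta+|x-y|}\lesssim\frac1{r^2}+U(x)+U(y),\qquad U=\mathcal M|\grad K*\xi'|+k_\delta*|\xi''|.
\]
The first part of $U$ is bounded in $L^2$. The integral of the second part against a marginal of $\eta$ is $O(\eps\log\frac1\delta)$. Since $X(s)=Y(s)$, it follows that
\[
\int_{E_r}\log\Big(1+\frac{\|X-Y\|_{L^\infty}}\delta\Big)\,d\pi\le C(r,\eps)+C\eps\log\frac1\delta.
\]
Dividing by $\log\frac1\delta$ and using Fatou's lemma, we find $\pi(E_r\cap\{X\ne Y\})\le C\eps$. Now let $\eps\to0$, then $r\to0$, and apply Lemma \ref{avoid}.
\end{proof}

\section{Global estimates for the Navier--Stokes equations}\label{S3}

We first recall the well-posedness theory for measure data.

\begin{theorem}[\cite{Os,GMO,GG}]
For every finite measure $\omega_0$ and $\nu>0$, equation \eqref{NS} has a unique solution in $C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and attains $\omega_0$ weakly. It is smooth for $t>0$. Equation \eqref{lin} has a positive continuous fundamental solution $\Gamma_\nu(t,x;s,y)$, $0\le s<t$, which has unit integral in $x$ and in $y$ and is bounded by $C_\nu h_{C_\nu(t-s)}(x-y)$. With
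\[
S_\nu(t)\mu=\int\Gamma_\nu(t,\cdot\,;0,y)\,d\mu(y),
\]
it holds that $\omega_\nu(t)=S_\nu(t)\omega_0$.
\end{theorem}

Thus $\sigma_\nu=S_\nu\sigma_0\ge0$ and $\xi_\nu=S_\nu\xi_0$, and $S_\nu(t)$ is a contraction on every $L^q$. It is convenient to treat past times and larger length scales with a single parameter. For $\theta=S_\nu\mu$ and $t,\tau>0$, we set
\[
\theta^{t,\tau}=\begin{cases}\theta(\tau/\nu)&\mbox{if }\tau\le\nu t,\\ h_{\tau-\nu t}*\theta(t)&\mbox{if }\tau>\nu t.\end{cases}
\]
As a function of $\tau$, this solves an advection-diffusion equation with unit diffusivity, whose divergence-free drift is switched off at $\tau=\nu t$. For $\tau>\nu t$,
\begin{equation}\label{gauss}
8\pi\tau\|\theta^{t,\tau}\|_{L^2}^2=\frac{\tau}{\tau-\nu t}\iint e^{-\frac{|x-y|^2}{8(\tau-\nu t)}}\,\theta(t,x)\theta(t,y)\,dxdy.
\end{equation}

We need the logarithmic Sobolev inequality with a remainder \cite{DEFFL}. In Euclidean form, it states that there is a universal $c_0>0$ such that, for $\lambda>0$ and $w\in H^1(\R^2)$ with $\|w\|_{L^2}=1$ and $|x|w\in L^2$,
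\begin{equation}\label{LSI}
\begin{aligned}
\Lambda_\lambda(w)&:=4\lambda\int|\grad w|^2dx-\int w^2\log w^2dx-\log(4\pi e^2\lambda)\\
&\ge c_0\inf_y\|w^2-h_\lambda(\cdot-y)\|_{L^1}^2.
\end{aligned}
\end{equation}
(The remainder in \cite{DEFFL} is the squared $L^2$ distance of $w$ to the multiples of the functions $g=h_\lambda(\cdot-y)^{1/2}$. It controls the one above because $\|w^2-g^2\|_{L^1}^2\le4(1-\langle w,g\rangle^2)$.)

Part (i) of the next lemma is the optimal smoothing estimate of Carlen and Loss \cite{CL}. We repeat their argument and keep the remainder.

\begin{lemma}\label{smooth}
Let $\rho=S_\nu\delta_{x_0}$.

\noindent(i) For all $q\in[1,\infty]$, it holds that $\|\rho^{t,\tau}\|_{L^q}\le\|h_\tau\|_{L^q}$. In particular, $8\pi\tau\|\rho^{t,\tau}\|_{L^2}^2\le1$.

\noindent(ii) For every $\eps>0$ there is $\delta>0$, depending only on $\eps$, with the following property. If $8\pi\tau_1\|\rho^{t,\tau_1}\|_{L^2}^2\ge1-\delta$, then
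\[
\inf_y\|\rho^{t,\tau}-h_\tau(\cdot-y)\|_{L^1}\le\eps
\]
for all $\tau\in(0,\tau_1)$ outside a set of measure at most $\eps\tau_1$.
\end{lemma}

\begin{proof}
Write $\rho$ for $\rho^{t,\tau}$. Given $\tau_1>0$ and $q_1\in(1,\infty)$, define $q(\tau)$ by $1-1/q=c\tau$, with $c$ such that $q(\tau_1)=q_1$. Put $\lambda=\tau/q$ and $w^2=\rho^q/\int\rho^q$. The drift does not contribute to the evolution of the norm, and
\[
\frac d{d\tau}\log\|\rho\|_{L^q}=\frac{q'}{q^2}\int w^2\log w^2-\frac{4(q-1)}{q^2}\int|\grad w|^2=-c\Lambda_\lambda(w)-c\log(4\pi e^2\lambda).
\]
The same identity holds for $h_\tau$, in which case $w^2=h_\lambda$ and $\Lambda_\lambda(w)=0$. Therefore
\[
J(\tau)=\log\big(\|h_\tau\|_{L^q}/\|\rho\|_{L^q}\big)\quad\mbox{satisfies}\quad J'=c\Lambda_\lambda(w)\ge0.
\]
As $\tau\to0$, we have $\|\rho\|_{L^q}\le(C_\nu/\tau)^{c\tau}\to1$ and $\|h_\tau\|_{L^q}\to1$. Hence $J\ge0$. This proves (i), the case $q=\infty$ being a limit.

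For (ii), take $q_1=2$, so that $c=1/(2\tau_1)$, and let $\delta\le\frac12$. Then $0\le J\le\delta$ on $(0,\tau_1)$, and the mean of $\Lambda_\lambda(w)$ over this interval is at most $2\delta$. Outside a set of measure $\eps\tau_1$, we thus have $\Lambda_\lambda(w)\le2\delta/\eps$. Fix such a $\tau$ and rescale it to $1$. Since $h_{1/q}=h_1^q/\int h_1^q$, inequality \eqref{LSI} and the bound on $J$ give, after a translation,
\[
\|\rho-h_1\|_{L^q}^q\le\|\rho^q-h_1^q\|_{L^1}\le C\big(\sqrt{\delta/\eps}+\delta\big).
\]
Both functions are probability densities and $q\le2$. So for $R\ge1$,
\[
\|\rho-h_1\|_{L^1}=2\int(h_1-\rho)_+\,dx\le CR\|\rho-h_1\|_{L^q}+2\int_{|x|>R}h_1\,dx.
\]
It remains to choose $R$ large and then $\delta$ small.
\end{proof}

By Minkowski's inequality, (i) extends to arbitrary measures, with their total variation as a factor. Since $\|K*\theta\|_{L^\infty}^2\lesssim\|\theta\|_{L^1}\|\theta\|_{L^\infty}$, we obtain
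\begin{equation}\label{uinf}
\|u_\nu(t)\|_{L^\infty}\lesssim(\nu t)^{-1/2}.
\end{equation}
Together with the $L^2$ contraction property, (i) also yields
\begin{equation}\label{kappa}
\sqrt\tau\,\|\xi_\nu^{t,\tau}\|_{L^2}\le\kappa(\tau):=\inf_{\xi_0=\xi'+\xi''}\big(\sqrt\tau\|\xi'\|_{L^2}+\|\xi''\|_{L^1}\big).
\end{equation}
The function $\kappa$ is bounded and tends to zero as $\tau\to0$.

We finally state the balance law for the energy in small scales. For $b>0$, let $G_b=h_b*G$. Then
\begin{equation}\label{Gb}
G-G_b=\int_0^bh_s\,ds,\qquad\grad G_b(x)=\big(1-e^{-|x|^2/4b}\big)K(x)^\perp.
\end{equation}
We define the energy flux by $\Pi_b(\omega)=Q(\grad G_b*\omega,\omega)$. It satisfies $|\Pi_b(\omega)|\lesssim|\omega|(\R^2)^3/b$.

\begin{lemma}\label{balance}
For $0<t_0<t$ and $a>\nu t$,
\[
\int_{\nu t_0}^a\|\omega_\nu^{t,\tau}\|_{L^2}^2\,d\tau=\int_{\nu t_0}^a\|\omega_\nu^{t_0,\tau}\|_{L^2}^2\,d\tau-\int_{t_0}^t\Pi_{2(a-\nu s)}(\omega_\nu(s))\,ds.
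\]
\end{lemma}

On the left-hand side, the range $\tau<\nu t$ is the dissipated energy. The range $\tau>\nu t$ is the energy that remains at scales below $\sqrt a$.

\begin{proof}
The integrand on the left does not depend on $t$ if $\tau<\nu t$. If $\tau>\nu t$, the viscous terms cancel and $\partial_t\omega_\nu^{t,\tau}=-h_{\tau-\nu t}*\grad\cdot(u_\nu\omega_\nu)$. With $b=2(a-\nu t)$, the time derivative of the left-hand side is therefore
\[
2\int_{\nu t}^a\int\omega_\nu u_\nu\cdot\grad h_{2(\tau-\nu t)}*\omega_\nu\,dxd\tau=\int\omega_\nu u_\nu\cdot\big(u_\nu^\perp-\grad G_b*\omega_\nu\big)\,dx
\]
by \eqref{Gb}. This equals $-\Pi_b(\omega_\nu)$.
\end{proof}

\section{The diagonal defect. Proof of Theorem \ref{T1}}\label{S4}

We begin with compactness. Let $\|\cdot\|_*$ be the norm dual to that of $W^{1,\infty}(\R^2)$.

\begin{lemma}\label{compact}
For $\theta_0\in L^1$, the functions $S_\nu(t)\theta_0$ are tight and equi-integrable, and they are equicontinuous in $t$ with respect to $\|\cdot\|_*$. The measures $\sigma_\nu(t)$ are tight and equicontinuous as well.
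\end{lemma}

\begin{proof}
By linearity and $L^1$ contraction, we may suppose that $0\le\theta_0\in L^1\cap L^\infty$. Then $\theta=S_\nu\theta_0$ is bounded in $L^1\cap L^\infty$, while $u_\nu$ is bounded in $L^1+L^\infty$. Hence
\[
\Big|\frac d{dt}\int\varphi\theta\,dx\Big|\lesssim\|\grad\varphi\|_{L^\infty}+\|\grad^2\varphi\|_{L^\infty}.
\]
This gives equicontinuity by mollifying $\varphi$, and tightness by taking $\varphi=1-\chi(\cdot/R)$. The same two choices in
\begin{equation}\label{weaknu}
\frac d{dt}\int\varphi\,\omega_\nu\,dx=Q(\grad\varphi,\omega_\nu)+\nu\int\Delta\varphi\,\omega_\nu\,dx=O\big(\|\grad^2\varphi\|_{L^\infty}\big)
\end{equation}
prove the claim for $\sigma_\nu=\omega_\nu-\xi_\nu\ge0$.
\end{proof}

The theorems of Arzel\`a--Ascoli and Dunford--Pettis now give the convergence in Theorem \ref{T1}. It is uniform in time with respect to $\|\cdot\|_*$, and the family $\{\xi(t)\}$ is equi-integrable. For $q<2$, the kernel $K$ is the sum of a bounded Lipschitz function and a function that is small in $L^q$. Therefore
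\begin{equation}\label{uconv}
u_\nu\to u=K*\omega\quad\mbox{in }C([0,T];L^q_\loc),\qquad q<2.
\end{equation}
From now on, $\nu\to0$ along such a sequence. The following lemma is Poupaud's construction \cite{Po}.

\begin{lemma}\label{defect}
Along a further subsequence, there is a Borel field $A(t,x)$ of symmetric matrices with $|A(t,x)|\le\sigma(t,\{x\})$ such that
\begin{equation}\label{Qconv}
Q(\grad\varphi,\omega_\nu(t))\to\mathcal L_t(\varphi):=Q(\grad\varphi,\omega(t))+\int A:\grad^2\varphi\,d\sigma(t)
\end{equation}
weakly-$\star$ in $L^\infty(0,T)$, whenever $\grad^2\varphi$ is bounded and uniformly continuous.
\end{lemma}

\begin{proof}
Let $\chi_r=\chi(\cdot/r)$, and split the integrand of $Q$ with $1-\chi_r(x-y)$ and $\chi_r(x-y)$. The first part is bounded and continuous. Its integral converges to $Q(\grad\varphi,\omega(t))$ as $\nu\to0$ and then $r\to0$.

In the second part we may replace $\omega_\nu$ by $\sigma_\nu$, by equi-integrability. We may also replace $\frac12K(x-y)\cdot(\grad\varphi(x)-\grad\varphi(y))$ by $\Theta(x-y):\grad^2\varphi(x)$, where $\Theta(x)$ is the symmetric part of $\frac12K(x)\otimes x$. Both errors vanish as $r\to0$, uniformly in $\nu$ and $t$. We are left with the measures $((\chi_r\Theta)*\sigma_\nu)\sigma_\nu\,dxdt$, which are dominated by $(\chi_r*\sigma_\nu)\sigma_\nu\,dxdt$. We take a narrow limit along subsequences, first in $\nu$ and then in $r$. Since $\chi_r*\sigma(t)$ decreases to $\sigma(t,\{x\})$, this limit has the form $A\,d\sigma(t)dt$ with the stated bound.
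\end{proof}

The defect acts as a second order operator on the atoms. If an atom is known to move along a smooth curve, such a term can be computed with quadratic test functions centered on that curve, compare \cite{DS} for the Keller--Segel model. Here we have no information on how atoms move, appear or disappear. We therefore integrate the center of the test function against the solution itself.

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{weaknu} and \eqref{Qconv}, the function $t\mapsto\int\varphi\,d\omega(t)$ is Lipschitz with derivative $\mathcal L_t(\varphi)$. We have to show that $A=0$. For symmetric $\Psi\in C_c^\infty(\R^2\times\R^2)$,
\begin{equation}\label{product}
\Big[\iint\Psi\,d\omega(s)d\omega(s)\Big]_{s=0}^{s=t}=2\int_0^t\int\mathcal L_s(\Psi(\cdot,y))\,d\omega(s,y)\,ds.
\end{equation}
Indeed, for symmetrized tensor products this is the product rule. Their linear combinations approximate $\Psi$ in $C^2$, and $|\mathcal L_s(\varphi)|\lesssim\|\grad^2\varphi\|_{L^\infty}$.

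Let $P$ be a symmetric matrix, $\zeta\in C_c^\infty(\R^2)$, and
\[
\Psi_r(x,y)=\frac12(x-y)\cdot P(x-y)\,\chi\Big(\frac{x-y}r\Big)\zeta\Big(\frac{x+y}2\Big).
\]
Then $|\Psi_r|\lesssim r^2$, $|\grad\Psi_r|\lesssim r$ and $|\grad^2\Psi_r|\lesssim1$. As $r\to0$, the left-hand side of \eqref{product} vanishes. The expression
\[
K(x-x')\cdot\big(\grad_x\Psi_r(x,y)-\grad_x\Psi_r(x',y)\big)
\]
is uniformly bounded. It is zero for $x=x'$ and $O(r/|x-x'|)$ otherwise. By dominated convergence, the contribution of $Q$ to \eqref{product} vanishes too. Finally, $\grad_x^2\Psi_r(x,y)$ converges boundedly to $P\zeta(x)$ for $x=y$ and to zero for $x\ne y$. Since $\omega(s)$ and $\sigma(s)$ have the same atoms, we arrive at
\[
\int_0^t\int\sigma(s,\{x\})\,\zeta(x)\,A(s,x):P\,d\sigma(s,x)\,ds=0
\]
for all $t$, $\zeta$ and $P$. Hence $\sigma(s,\{x\})A(s,x)=0$ almost everywhere with respect to $d\sigma(s)ds$. As $|A(s,x)|\le\sigma(s,\{x\})$, we conclude that $A=0$.
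\end{proof}

In particular, \eqref{Qconv} holds with $A=0$ and without passing to a further subsequence. We record one more consequence. Let $g$ be smooth and even, with bounded first and second derivatives. Take $\Psi=g(x-y)\chi(x/n)\chi(y/n)$ in \eqref{product} and let $n\to\infty$. Dominated convergence gives
\begin{equation}\label{pair}
\Big[\frac12\iint g(x-y)\,d\omega(s)d\omega(s)\Big]_{s=0}^{s=t}=\int_0^tQ(\grad g*\omega(s),\omega(s))\,ds,
\end{equation}
provided that the integrals on the left converge absolutely.

\section{Persistence of the vortices. Proof of Theorem \ref{T2}(i)}\label{S5}

We now work under the hypotheses of Theorem \ref{T2}. Let $\rho_i=S_\nu\delta_{z_i^0}$, so that $\sigma_\nu=\sum_i\gamma_i\rho_i$, and let $t_*=L^{-2}$. Our first lemma shows that different vortices do not mix before time $t_*$.

\begin{lemma}\label{sep}
Let $N\ge2$ and $4R=\min_{i\ne j}|z_i^0-z_j^0|$. For $t\le t_*$, the mass of $\rho_i(t)$ outside $B_R(z_i^0)$ is at most $\nu$.
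\end{lemma}

\begin{proof}
Let $\varphi=\exp\big(2L(1-\chi(2(x-z_i^0)/R))\big)$. This function equals $1$ at $z_i^0$ and $\nu^{-2}$ outside $B_R(z_i^0)$. It satisfies $|\grad\varphi|\lesssim L\varphi$ and $|\grad^2\varphi|\lesssim L^2\varphi$. Distinguishing whether or not $|x-y|\le1/L$, we see that
\[
|\grad\varphi(x)-\grad\varphi(y)|\lesssim L^2|x-y|\big(\varphi(x)+\varphi(y)\big),
\]
and so $|Q(\grad\varphi,\rho_i)|\lesssim L^2\int\varphi\rho_i$. The field $K*\xi_\nu$ is bounded because $p>2$. As long as the claim holds for all vortices, we also have on $B_R(z_i^0)$ that
\[
|K*\rho_j|\lesssim1+(\nu\|\rho_j\|_{L^\infty})^{1/2}\lesssim1+t^{-1/2}\quad\mbox{for }j\ne i.
\]
Consequently,
\[
\frac d{dt}\int\varphi\rho_i\,dx\lesssim\big(L^2+Lt^{-1/2}\big)\int\varphi\rho_i\,dx.
\]
For $t\le t_*$, this gives $\int\varphi\rho_i\lesssim1$, and the mass outside $B_R(z_i^0)$ is $O(\nu^2)$. A continuity argument completes the proof.
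\end{proof}

We measure the deviation from Lamb--Oseen vortices by
\[
d_t(\tau)=\sum_i\gamma_i^2\big(1-8\pi\tau\|\rho_i^{t,\tau}\|_{L^2}^2\big),\qquad\alpha(t)=\max_i\inf_y\|\rho_i(t)-h_{\nu t}(\cdot-y)\|_{L^1}.
\]
Every term in $d_t$ is nonnegative by Lemma \ref{smooth}, and $\alpha\le2$. Let $\kappa_\nu(\tau)=\kappa(\tau)$ if $N=1$ and $\kappa_\nu(\tau)=\kappa(\tau)+\nu+\tau$ if $N\ge2$. We also set
\[
I_\nu(\alpha)=\int_1^\infty\min\Big\{1,\frac{\alpha s}{s-1},\frac1{\nu^2s}\Big\}\frac{ds}s.
\]
Then $I_\nu(\alpha)\lesssim\alpha L+1$. For fixed $\nu$, moreover, $I_\nu(\alpha)\to0$ as $\alpha\to0$.

\begin{lemma}\label{key}
Let $0<t_0<t\le T$ and $2\nu T\le a\le1$. If $N\ge2$, suppose that $t\le t_*$. Then
\begin{equation}\label{expand}
8\pi\tau\|\omega_\nu^{t,\tau}\|_{L^2}^2=\sum_i\gamma_i^2-d_t(\tau)+O(\kappa_\nu(\tau))
\end{equation}
and
\begin{equation}\label{keyineq}
\int_{\nu t_0}^ad_t\,\frac{d\tau}\tau\lesssim I_\nu(\alpha(t_0))+\int_{\nu t_0}^a\kappa_\nu\,\frac{d\tau}\tau+\Big|\int_{t_0}^t\Pi_{2(a-\nu s)}(\omega_\nu(s))\,ds\Big|.
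\end{equation}
\end{lemma}

\begin{proof}
We expand the square in \eqref{expand}. The terms containing $\xi_\nu$ are $O(\kappa)$ by \eqref{kappa}. If $N\ge2$, Lemma \ref{sep} shows that $\rho_i^{t,\tau}$ has mass $O(\nu+\tau)$ outside $B_{2R}(z_i^0)$. These balls are disjoint and $\rho_j^{t,\tau}\le1/\tau$. Hence $\tau\int\rho_i^{t,\tau}\rho_j^{t,\tau}\lesssim\nu+\tau$ for $i\ne j$, which proves \eqref{expand}.

Inserting \eqref{expand} at the times $t$ and $t_0$ into Lemma \ref{balance}, we obtain \eqref{keyineq} with $\int_{\nu t_0}^ad_{t_0}\,d\tau/\tau$ in place of $I_\nu$. To estimate this integral, write $\tau=\nu t_0s$ with $s>1$. The right-hand side of \eqref{gauss} equals $1$ for every translate of $h_{\nu t}$. Therefore $d_{t_0}(\tau)\lesssim\alpha(t_0)s/(s-1)$.

Next, $M(t)=\int|x-z_i^0|^2\rho_i(t)\,dx$ vanishes initially and satisfies $M'\le2\|u_\nu\|_{L^\infty}\sqrt M+4\nu$. By \eqref{uinf}, it follows that $M(t)\lesssim t/\nu$. Using $e^{-x}\ge1-x$ in \eqref{gauss}, we deduce that $d_{t_0}(\tau)\lesssim1/(\nu^2(s-1))$. Since also $d_{t_0}\lesssim1$, the three bounds give \eqref{keyineq}.
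\end{proof}

For $\xi_0\in L^1$, the integral of $\kappa/\tau$ may diverge at zero, so we cannot send $t_0$ to zero in \eqref{keyineq}. Instead we apply the inequality twice. The first application finds a good starting time for the second.

\begin{lemma}\label{atoms}
For all $t\in[0,T]$,
\begin{equation}\label{atomineq}
\sum_{x\in\R^2}\sigma(t,\{x\})^2\ge\sum_i\gamma_i^2.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that
\begin{equation}\label{oL}
\int_{\nu t_*}^1d_{t_*}\,\frac{d\tau}\tau=o(L).
\end{equation}
We use \eqref{keyineq} with $a=1$ and $t=t_*$, in which case the flux term is bounded. For every fixed $k$, the integral of $\kappa_\nu/\tau$ over $(\nu^{k+1}/2,1)$ is $o(L)$, because $\kappa(0+)=0$. The choice $t_0=\nu^k$ thus gives
\[
\int_{\nu^{k+1}}^{\nu^2}d_{t_*}\,\frac{d\tau}\tau\le CL
\]
for small $\nu$, with $C$ independent of $k$. Hence there is $\tau_1\in[\nu^{k+1},\nu^2]$ with $d_{t_*}(\tau_1)\le C/(k-1)$.

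Given $\eps<1/(2N)$, we fix $k$ so large that Lemma \ref{smooth}(ii) applies to every $\rho_i$. The $N$ exceptional sets do not cover $(\tau_1/2,\tau_1)$. Since $\tau_1<\nu t_*$, this yields a time $t_1\in(\nu^k/2,\nu)$ with $\alpha(t_1)\le\eps$. Now \eqref{keyineq} with $t_0=t_1$ bounds the integral in \eqref{oL} by $C\eps L+o(L)$. As $\eps$ is arbitrary, the claim follows.

\emph{Step 2.} Fix $t>0$. By \eqref{oL}, \eqref{expand} and Lemma \ref{balance}, applied between $t_*$ and $t$,
\[
\int_{\nu t_*}^18\pi\tau\|\omega_\nu^{t,\tau}\|_{L^2}^2\,\frac{d\tau}\tau\ge L\sum_i\gamma_i^2-o(L).
\]
By \eqref{kappa}, the same holds with $\sigma_\nu$ in place of $\omega_\nu$. The quantity $8\pi\tau\|\sigma_\nu^{t,\tau}\|_{L^2}^2$ is bounded. For fixed $r\in(0,1)$, the ranges $\tau<L\nu$ and $\tau>r$ therefore contribute $O(\log L)$. In the remaining range, \eqref{gauss} bounds this quantity by
\[
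(1+o(1))\iint e^{-|x-y|^2/8r}\sigma_\nu(t,x)\sigma_\nu(t,y)\,dxdy.
\]
We divide by $L$, let $\nu\to0$ and then $r\to0$, and obtain \eqref{atomineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
\emph{Step 1. One vortex.} Let $N=1$. The measure $\sigma(t)$ has mass $\gamma_1$, so \eqref{atomineq} forces $\sigma(t)=\gamma_1\delta_{z(t)}$, with $z$ continuous. To prove \eqref{half}, we test \eqref{weak} between $s$ and $t$ with the components of
\[
\varphi(x)=(x-z(s))\,\chi\Big(\frac{x-z(s)}r\Big).
\]
With $m$ from \eqref{m}, we have $|\int\varphi\xi|\lesssim rm(r)$. The integrand of $Q$ is $O(1/(r+|x-y|))$, and the atom does not interact with itself. Hence $|Q(\grad\varphi,\omega)|\lesssim m(r)/r$. If $|t-s|\le r^2$ and $|z(t)-z(s)|\le r$, it follows that
\[
|z(t)-z(s)|\lesssim rm(r).
\]
For small $r$, this bound is less than $r/2$, and the second condition can be dropped by continuity. This proves \eqref{half}.

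\emph{Step 2. The equation for $\sigma$.} From now on, $\xi_0\in L^p$ with $2<p<\infty$, and $N$ is arbitrary. Then $v$ is bounded and continuous. By \eqref{uconv} with $q=p/(p-1)$, the function $\xi$ is a distributional solution of $\partial_t\xi+\grad\cdot(u\xi)=0$. Subtracting this equation from \eqref{weak} gives
\begin{equation}\label{sigmaeq}
\frac d{dt}\int\varphi\,d\sigma=Q(\grad\varphi,\sigma)+\int v\cdot\grad\varphi\,d\sigma.
\end{equation}

\emph{Step 3. No exchange of mass.} Suppose that $\sigma(s)=\sum_i\gamma_i\delta_{y_i}$ with distinct points $y_i$. Choose $R$ such that the balls $B_{4R}(y_i)$ are disjoint, and let $\varphi_i=\chi((\cdot-y_i)/2R)$. Define
\[
a_i(t)=\sigma(t,B_R(y_i)),\qquad\ell(t)=\sum_i(\gamma_i-a_i(t)),\qquad g(t)=\sum_i\Big|\int\varphi_i\,d\sigma(t)-\gamma_i\Big|.
\]
Thus $\ell$ is the mass outside the balls $B_R(y_i)$. All $\grad\varphi_i$ vanish on these balls, so \eqref{sigmaeq} gives $|g'|\lesssim\ell$. Since $a_i\le\gamma_i+g$, we have with $\gamma_*=\min_i\gamma_i$ that
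\[
\sum_ia_i^2\le\sum_i\gamma_i^2-\sum_i\gamma_i(\gamma_i+g-a_i)+Cg\le\sum_i\gamma_i^2-\gamma_*\ell+Cg.
\]
On the other hand, $\sum_i\gamma_i^2\le\sum_ia_i^2+\ell^2$ by \eqref{atomineq}. For $t$ near $s$, narrow continuity gives $\ell\le\gamma_*/2$, and hence $\ell\lesssim g$. By Gronwall's lemma, $g=\ell=0$ near $s$. Then $a_i=\gamma_i$, and \eqref{atomineq} shows that the mass in each ball is a single atom. Test functions in \eqref{sigmaeq} that are affine near one atom and vanish near the others yield \eqref{VW2}.

\emph{Step 4. No collisions.} By Step 3, the assertion holds on an interval $[0,T_*)$. It extends to $T_*$, and beyond if $T_*<T$, provided that the distances between the vortices stay bounded below. Apply \eqref{pair} to the bounded kernel $G_b-G_1$ and $t<T_*$. The right-hand side is $\int_0^t(\Pi_b-\Pi_1)(\omega)\,ds$. On the left, the self-interactions of the atoms are constant and cancel. We let $b\to0$, using Lemma \ref{flux} of the appendix and the bound $\|G-G_b\|_{L^2}\lesssim\sqrt b$. The terms that involve $\xi$ or $\Pi_1$ are bounded, and we are left with
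\[
\sum_{i\ne j}\gamma_i\gamma_j\,(G-G_1)\big(z_i(t)-z_j(t)\big)\lesssim1.
\]
The function $G-G_1$ is positive and blows up at the origin. This gives the required lower bound.
\end{proof}

\section{Renormalization. Proof of Theorem \ref{T2}(ii)}\label{S6}

By part (i), the limiting velocity satisfies the assumptions of Section \ref{S2}. We construct its flow and then identify $\xi$ by the duality argument of \cite{CS,CNSS,NS}. For $t\in(0,T]$ and $0\le\psi\in L^1\cap L^\infty$, the function
\[
f_\nu(s,y)=\int\Gamma_\nu(t,x;s,y)\psi(x)\,dx
\]
solves the backward problem
\[
-\partial_sf_\nu-u_\nu\cdot\grad f_\nu=\nu\Delta f_\nu,\qquad f_\nu(t)=\psi.
\]
It satisfies $0\le f_\nu\le\|\psi\|_{L^\infty}$, has constant integral, and is equicontinuous as in Lemma \ref{compact}. By \eqref{uconv}, a subsequence converges weakly-$\star$ in $L^\infty$, for every $s\in[0,t]$, to a solution $f$ of the transport equation. This solution obeys the same bounds, and $f(t)=\psi$. The same reasoning applies to the forward solutions $S_\nu\psi$.

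\begin{lemma}\label{flow}
The field $u$ has a unique regular Lagrangian flow $X$. Each map $X_t$ preserves the Lebesgue measure and is invertible up to null sets. Moreover, $f_\nu(0)\to\psi\circ X_t$ weakly-$\star$ in $L^\infty$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{super} to a forward solution with the positive initial datum $h_1$. By Lemma \ref{det}, the resulting measure $\eta$ selects one integral curve $X_\cdot(x)$ for a.e.\ $x$. If $\eta'$ is any other admissible measure, Lemma \ref{det} applied to $\eta+\eta'$ shows that $\eta'$ is concentrated on the same curves. Hence there is no regular Lagrangian flow other than $X$, and every solution $\theta$ as in Theorem \ref{super} satisfies $\theta(s)\,dx=(X_s)_\#(\theta(0)\,dx)$.

Take for $\psi$ the indicator function of a large ball. The forward solution is bounded by $1$, which gives $(X_t)_\#dx\le dx$. The backward solution gives $\psi\,dx=(X_t)_\#(f(0)\,dx)\le(X_t)_\#dx$. Thus $X_t$ preserves the measure. It is essentially injective by Lemma \ref{det}, applied to $\eta$ at time $t$. For general $\psi$, the identity $\psi\,dx=(X_t)_\#(f(0)\,dx)$ now means that $f(0)=\psi\circ X_t$. In particular, this limit does not depend on the subsequence.
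\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
For $\theta_0\in L^1$, Fubini's theorem and Lemma \ref{flow} yield
\[
\int\psi\,S_\nu(t)\theta_0\,dx=\int f_\nu(0)\,\theta_0\,dx\to\int(\psi\circ X_t)\,\theta_0\,dx.
\]
Hence $S_\nu(t)\theta_0$ converges weakly to $\theta(t)=\theta_0\circ X_t^{-1}$. In particular, $\xi(t)=\xi_0\circ X_t^{-1}$. Then $\beta(\xi(t))=\beta(\xi_0)\circ X_t^{-1}$, which is a distributional solution by a change of variables.

To prove strong convergence, suppose first that $\theta_0\in L^1\cap L^\infty$, and let $t_\nu\to t$. By Lemma \ref{compact}, both $S_\nu(t_\nu)\theta_0$ and $\theta(t_\nu)$ converge weakly in $L^2$ to $\theta(t)$. Their norms do not exceed $\|\theta_0\|_{L^2}=\|\theta(t)\|_{L^2}$, so they converge strongly. Thus $S_\nu\theta_0\to\theta$ in $C([0,T];L^2)$. By tightness and boundedness, the same holds in every $L^q$ with $q<\infty$. Finally, $S_\nu(t)$ and composition with $X_t^{-1}$ are contractions on $L^q$, so the statement for $\xi_0$ follows by density.
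\end{proof}

\section{Energy conservation. Proof of Theorem \ref{T3}}\label{S7}

For $\xi_0\in L^2$, we can show that every term on the right-hand side of \eqref{keyineq} is small. For the flux term, this relies on the absence of a defect.

\begin{lemma}\label{small}
Under the hypotheses of Theorem \ref{T3},
\[
\sup_{0<t\le T}\int_{2\nu t}^{4\nu t}d_t\,\frac{d\tau}\tau\to0\quad\mbox{as }\nu\to0.
\]
\end{lemma}

\begin{proof}
We now have $\kappa_\nu(\tau)\lesssim\sqrt\tau$. Fix $\nu$ and $t$. The right-hand side of \eqref{keyineq} stays bounded as $t_0\to0$, so $d_t/\tau$ is integrable at zero. Hence $d_t(\tau_j)\to0$ along some sequence $\tau_j\to0$. Lemma \ref{smooth}(ii) provides times $t_j\to0$ with $\alpha(t_j)\to0$. Choosing $t_0=t_j$ in \eqref{keyineq}, we obtain
\begin{equation}\label{zero}
\int_0^ad_t\,\frac{d\tau}\tau\lesssim\sqrt a+\Big|\int_0^t\Pi_{2(a-\nu s)}(\omega_\nu(s))\,ds\Big|.
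\end{equation}

Next, fix $a$ and let $\nu\to0$. Since $\omega_\nu\to\omega$ uniformly with respect to $\|\cdot\|_*$, the matrices $\grad^2G_{2(a-\nu s)}*\omega_\nu(s)$ converge uniformly on $[0,T]\times\R^2$ to $\grad^2G_{2a}*\omega(s)$. The limit is Lipschitz in space and continuous in $s$ with values in $L^\infty$. We approximate it by functions that are piecewise constant in time and apply \eqref{Qconv} with $A=0$. It follows that the flux integral in \eqref{zero} converges to $\int_0^t\Pi_{2a}(\omega)\,ds$. The convergence is uniform in $t$ because the integrands are bounded. Therefore
\[
\limsup_{\nu\to0}\sup_{0<t\le T}\int_{2\nu t}^{4\nu t}d_t\,\frac{d\tau}\tau\lesssim\sqrt a+\int_0^T|\Pi_{2a}(\omega(s))|\,ds.
\]
The right-hand side vanishes as $a\to0$, by Lemma \ref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $t=t_\nu\in(0,T]$ be arbitrary. Lemma \ref{small} provides $\tau_1\in[2\nu t,4\nu t]$ with $d_t(\tau_1)\to0$. By Lemma \ref{smooth}(ii), there are then $s_\nu\to0+$ and points $y_\nu$ such that
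\[
\tilde\rho_\nu(x)=\nu t\,\rho_1\big(t,y_\nu+\sqrt{\nu t}\,x\big)\quad\mbox{satisfies}\quad\|h_{s_\nu}*\tilde\rho_\nu-h_{1+s_\nu}\|_{L^1}\to0.
\]
Thus $\tilde\rho_\nu\to h_1$ in distributions. Since $\|\tilde\rho_\nu\|_{L^2}\le\|h_1\|_{L^2}$, the convergence is strong in $L^2$. It is also strong in $L^1$, because all these functions are probability densities. This shows that $\sup_t\alpha(t)\to0$. Let $z_\nu(t)$ be almost optimal centers in the definition of $\alpha(t)$. They converge uniformly to $z_1(t)$, because $\sigma_\nu\to\gamma_1\delta_{z_1}$ uniformly. Together with Theorem \ref{T2}(ii), this proves the first assertion.

For the second one, we check that the logarithmic moment stays finite. Let $w(x)=\log\max\{|x|,R\}$ with $R=2+\max_t|z_1(t)|$. Integrating along the flow, we find
\[
\int w|\xi(t)|\,dx\le\int w|\xi_0|\,dx+\int_0^t\int(|v|+\gamma_1)|\xi|\,dxds.
\]
This is finite since $\|v\|_{L^4}\lesssim\|\xi\|_{L^{4/3}}$. We may therefore use \eqref{pair} with $g=G_b$, which reads
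\[
\Big[\frac12\int\xi\,G_b*\xi\,dx+\gamma_1G_b*\xi(z_1)\Big]_{s=0}^{s=t}=\int_0^t\Pi_b(\omega(s))\,ds.
\]
As $b\to0$, the left-hand side converges to $H(t)-H(0)$ because $\|G-G_b\|_{L^2}\to0$. The right-hand side vanishes by Lemma \ref{flux}.
\end{proof}

\section*{Appendix: An estimate on the energy flux}

The following lemma was used in Sections \ref{S5} and \ref{S7}.

\begin{lemma}\label{flux}
Let $\omega=\sum_{i=1}^N\gamma_i\delta_{z_i}+\xi$ with distinct points $z_i$ and $\xi\in L^1\cap L^2(\R^2)$. Then $\Pi_b(\omega)\to0$ as $b\to0$. Moreover, $\Pi_b(\omega)$ is bounded uniformly in $b$, in terms of $\sum_i|\gamma_i|$, $\|\xi\|_{L^1\cap L^2}$ and a lower bound on the distances $|z_i-z_j|$.
\end{lemma}

\begin{proof}
For three points $x,y,w$, let $p_1=x-y$, $p_2=y-w$ and $p_3=w-x$. Put $k_j=K(p_j)$, $e_j=e^{-|p_j|^2/4b}$ and $k=k_1+k_2+k_3$. We insert \eqref{Gb} into the definition of $\Pi_b$ and average over cyclic permutations. Since $\sum_jk\cdot k_j^\perp=0$, this gives
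\[
\Pi_b(\omega)=\frac16\iiint T_b\,d\omega\,d\omega\,d\omega,\qquad T_b=-\sum_j(1-e_j)\,k\cdot k_j^\perp=\sum_je_j\,k\cdot k_j^\perp.
\]
If two of the points coincide, then $k=0$ and so $T_b=0$. Otherwise $T_b\to0$ as $b\to0$.

We claim that $|T_b|\lesssim D^{-2}$, where $D=\max_j|p_j|$. Suppose that $p_1$ is the shortest side, so that $|p_2|,|p_3|\ge D/2$, and write
\[
T_b=(e_1-e_3)(k_2+k_3)\cdot k_1^\perp+(e_2-e_3)\,k\cdot k_2^\perp.
\]
By \eqref{Kid}, $|k_2+k_3|\lesssim|p_1|/D^2$. The derivative of $r\mapsto e^{-r^2/4b}$ is $O(1/r)$ uniformly in $b$, so that $|e_2-e_3|\lesssim|p_1|/D$. Since $|k|+|k_1|\lesssim1/|p_1|$ and $|k_2|\lesssim1/D$, the claim follows.

By dominated convergence, it remains to integrate $D^{-2}$ over triples of distinct points. Triples that contain two different vortices give a bounded contribution. Those that contain only the vortex $z_i$ are controlled by
\[
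\iint\frac{|\xi(x)||\xi(y)|}{|x-z_i|^2+|y-z_i|^2}\,dxdy\lesssim\|\xi\|_{L^2}^2,
\]
which is Schur's test with the weight $|x-z_i|^{-1}$. The remaining triples are controlled by
\[
\int|\xi|\,\big(|\cdot|^{-1}*|\xi|\big)^2dx\lesssim\|\xi\|_{L^2}\|\xi\|_{L^{4/3}}^2,
\]
by the Hardy--Littlewood--Sobolev inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} {\sc Ambrosio, L., and Crippa, G.} Continuity equations and ODE flows with non-smooth velocity. {\em Proc. Roy. Soc. Edinburgh Sect. A 144} (2014), 1191--1244.

\bibitem{Bj} {\sc Bjorland, C.} The vortex-wave equation with a single vortex as the limit of the Euler equation. {\em Comm. Math. Phys. 305} (2011), 131--151.

\bibitem{BC} {\sc Bouchut, F., and Crippa, G.} Lagrangian flows for vector fields with gradient given by a singular integral. {\em J. Hyperbolic Differ. Equ. 10} (2013), 235--282.

\bibitem{CL} {\sc Carlen, E.~A., and Loss, M.} Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the 2-D Navier--Stokes equation. {\em Duke Math. J. 81} (1995), 135--157.

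\bibitem{CLLS} {\sc Cheskidov, A., Lopes Filho, M.~C., Nussenzveig Lopes, H.~J., and Shvydkoy, R.} Energy conservation in two-dimensional incompressible ideal fluids. {\em Comm. Math. Phys. 348} (2016), 129--143.

\bibitem{CCS} {\sc Ciampa, G., Crippa, G., and Spirito, S.} Strong convergence of the vorticity for the 2D Euler equations in the inviscid limit. {\em Arch. Ration. Mech. Anal. 240} (2021), 295--326.

\bibitem{CDL} {\sc Crippa, G., and De Lellis, C.} Estimates and regularity results for the DiPerna--Lions flow. {\em J. Reine Angew. Math. 616} (2008), 15--46.

\bibitem{CLMN} {\sc Crippa, G., Lopes Filho, M.~C., Miot, E., and Nussenzveig Lopes, H.~J.} Flows of vector fields with point singularities and the vortex-wave system. {\em Discrete Contin. Dyn. Syst. 36} (2016), 2405--2417.

\bibitem{CNSS} {\sc Crippa, G., Nobili, C., Seis, C., and Spirito, S.} Eulerian and Lagrangian solutions to the continuity and Euler equations with $L^1$ vorticity. {\em SIAM J. Math. Anal. 49} (2017), 3973--3998.

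\bibitem{CS} {\sc Crippa, G., and Spirito, S.} Renormalized solutions of the 2D Euler equations. {\em Comm. Math. Phys. 339} (2015), 191--198.

\bibitem{DP} {\sc De Rosa, L., and Park, J.} No anomalous dissipation in two-dimensional incompressible fluids. Preprint arXiv:2403.04668, 2024.

\bibitem{De} {\sc Delort, J.-M.} Existence de nappes de tourbillon en dimension deux. {\em J. Amer. Math. Soc. 4} (1991), 553--586.

\bibitem{DL} {\sc DiPerna, R.~J., and Lions, P.-L.} Ordinary differential equations, transport theory and Sobolev spaces. {\em Invent. Math. 98} (1989), 511--547.

\bibitem{DEFFL} {\sc Dolbeault, J., Esteban, M.~J., Figalli, A., Frank, R.~L., and Loss, M.} Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. {\em Camb. J. Math. 13} (2025), 359--430.

\bibitem{DS} {\sc Dolbeault, J., and Schmeiser, C.} The two-dimensional Keller--Segel model after blow-up. {\em Discrete Contin. Dyn. Syst. 25} (2009), 109--121.

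\bibitem{ELL} {\sc Elgindi, T.~M., Lopes Filho, M.~C., and Nussenzveig Lopes, H.~J.} Absence of anomalous dissipation for vortex sheets. Preprint arXiv:2504.18523, 2025.

\bibitem{GG} {\sc Gallagher, I., and Gallay, T.} Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity. {\em Math. Ann. 332} (2005), 287--327.

\bibitem{Ga} {\sc Gallay, T.} Interaction of vortices in weakly viscous planar flows. {\em Arch. Ration. Mech. Anal. 200} (2011), 445--490.

\bibitem{GMO} {\sc Giga, Y., Miyakawa, T., and Osada, H.} Two-dimensional Navier--Stokes flow with measures as initial vorticity. {\em Arch. Ration. Mech. Anal. 104} (1988), 223--250.

\bibitem{LM} {\sc Lacave, C., and Miot, E.} Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex. {\em SIAM J. Math. Anal. 41} (2009), 1138--1163.

\bibitem{Li} {\sc Li, S.} Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign. Preprint arXiv:2611.39779, 2026.

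\bibitem{LMN} {\sc Lopes Filho, M.~C., Miot, E., and Nussenzveig Lopes, H.~J.} Existence of a weak solution in $L^p$ to the vortex-wave system. {\em J. Nonlinear Sci. 21} (2011), 685--703.

\bibitem{Maj} {\sc Majda, A.~J.} Remarks on weak solutions for vortex sheets with a distinguished sign. {\em Indiana Univ. Math. J. 42} (1993), 921--939.

\bibitem{Mar} {\sc Marchioro, C.} On the inviscid limit for a fluid with a concentrated vorticity. {\em Comm. Math. Phys. 196} (1998), 53--65.

\bibitem{MP} {\sc Marchioro, C., and Pulvirenti, M.} On the vortex-wave system. In {\em Mechanics, Analysis and Geometry: 200 Years after Lagrange}. North-Holland, Amsterdam, 1991, pp.~79--95.

\bibitem{NN} {\sc Nguyen, T.~T., and Nguyen, T.~T.} The inviscid limit of Navier--Stokes equations for vortex-wave data on $\R^2$. {\em SIAM J. Math. Anal. 51} (2019), 2575--2598.

\bibitem{NS} {\sc Nobili, C., and Seis, C.} Renormalization and energy conservation for axisymmetric fluid flows. arXiv preprint, 2019.

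\bibitem{Os} {\sc Osada, H.} Diffusion processes with generators of generalized divergence form. {\em J. Math. Kyoto Univ. 27} (1987), 597--619.

\bibitem{Po} {\sc Poupaud, F.} Diagonal defect measures, adhesion dynamics and Euler equation. {\em Methods Appl. Anal. 9} (2002), 533--561.

\bibitem{Sch} {\sc Schochet, S.} The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation. {\em Comm. Partial Differential Equations 20} (1995), 1077--1104.

\bibitem{Tu} {\sc Turkington, B.} On the evolution of a concentrated vortex in an ideal fluid. {\em Arch. Ration. Mech. Anal. 97} (1987), 75--87.

\bibitem{WYZ} {\sc Wang, C., Yue, J., and Zhang, Z.} The Navier--Stokes equations in $\R^2_+$ with point vortex initial data: Zero-viscosity limit. Preprint arXiv:2604.05787, 2026.

\end{thebibliography}

\end{document}
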